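\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\mat}[4]{\begin{psmallmatrix}#1&#2\\#3&#4\end{psmallmatrix}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Failure of strong convergence]{Failure of strong convergence for congruence representations of the modular group}
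\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the regular representations of $\SL_2(\F_p)$, with the constants removed, do not converge strongly to the regular representation of $\SL_2(\Z)$ along any sequence of primes. The operator norms are too large by a power, and our exponent is optimal if Selberg's eigenvalue conjecture holds. Strong convergence also fails for every subgroup of critical exponent greater than $1/2$, and the natural cubic Cayley graphs of $\PSL_2(\F_p)$ are not almost Ramanujan. The obstruction is a theta function of weight $1/2$ with values in the Weil representation.
\end{abstract}
\maketitle

\section{Introduction}

The congruence quotients of $\Gamma:=\SL_2(\Z)$ are among the oldest sources of expander graphs, and it is a basic problem to decide how well they expand. For a prime $p\geq5$, let $\rho_p$ be the representation of $\Gamma$ on the functions of mean zero on $\SL_2(\F_p)$, and let $\lambda$ be the regular representation on $\ell^2(\Gamma)$. One says that $\rho_p$ \emph{converges strongly} to $\lambda$ if
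\begin{equation}\label{eq:strong}
\lim_{p\to\infty}\|\rho_p(a)\|=\|\lambda(a)\|\qquad\text{for all }a\in\C[\Gamma].
\end{equation}
This would mean that, for any fixed generators, the Cayley graphs of $\SL_2(\F_p)$ have asymptotically the largest spectral gap that their common covering graph allows.

Strong convergence is known for several random models, by work of Haagerup--Thorbj{\o}rnsen \cite{HT}, Collins--Male \cite{CM} and Bordenave--Collins \cite{BC}. Hide--Magee \cite{HM} used it to construct hyperbolic surfaces with nearly optimal spectral gap, and through their method \eqref{eq:strong} may be seen as a strengthening of the asymptotic form of Selberg's eigenvalue conjecture \cite{Sel}. In the search for explicit examples, the congruence representations of $\Gamma$ are the natural candidates, see the surveys \cite{Mag}, \cite{vH}. We study the following form of this problem.

\begin{question}\label{q:main}
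Does $\rho_p$ converge strongly to $\lambda$? In particular, are the Cayley graphs of $\PSL_2(\F_p)$ almost Ramanujan when the generators are fixed elements of $\PSL_2(\Z)$ whose own Cayley graph is a tree?
\end{question}

Here a sequence of $d$-regular graphs is \emph{almost Ramanujan} if its non-trivial eigenvalues are at most $2\sqrt{d-1}+o(1)$ in absolute value. The expectation that the modular group produces optimal expanders goes back to Buck \cite{Buck}, who considered the action on $\PP^1(\F_p)$. Related numerical experiments were made by Lafferty--Rockmore \cite{LR} and Rivin--Sardari \cite{RS}. A uniform spectral gap follows from Selberg's $3/16$ theorem, and it holds for all non-elementary subgroups by Bourgain--Gamburd \cite{BG}. The closest negative result that we know is due to Magee--de la Salle \cite{MdlS}: no sequence of finite dimensional unitary representations of $\SL_4(\Z)$ converges strongly to the regular representation. There can be no such obstruction for $\Gamma$, which is virtually free and does admit strongly convergent sequences.

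\subsection{Main results}
We show that the answer to both parts of Question \ref{q:main} is no. Write $\|\gamma\|$ for the Frobenius norm of a matrix, and put
\[
B_R:=\{\gamma\in\Gamma:\|\gamma\|\leq R\},\qquad R\geq2,
\]
so that $|B_R|\asymp R^2$. We identify a finite set $E\subset\Gamma$ with $\sum_{\gamma\in E}\gamma\in\C[\Gamma]$. Let $\theta\geq0$ be such that the non-zero Laplace spectrum of every surface $\Gamma(p)\backslash\HH$ lies in $[1/4-\theta^2,\infty)$. By Kim--Sarnak \cite{KS} we may take $\theta=7/64$, and Selberg's conjecture predicts $\theta=0$.

\begin{theorem}\label{thm:main}
For every $R\geq2$ there is a set $E\subset B_R$ such that
\begin{equation}\label{eq:lower}
\liminf_{p\to\infty}\|\rho_p(E)\|\gg R^{3/2}.
\end{equation}
On the other hand, every set $E\subset B_R$ satisfies
\begin{equation}\label{eq:upper}
\|\lambda(E)\|\ll R\log R,\qquad\limsup_{p\to\infty}\|\rho_p(E)\|\ll R^{3/2+\theta}(\log R)^{1/2}.
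\end{equation}
The implied constants are absolute. In particular, no subsequence of $(\rho_p)$ converges strongly to $\lambda$, and under Selberg's conjecture the exponent $3/2$ is sharp.
\end{theorem}

\subsubsection{Thin subgroups}
The large norms come from one irreducible constituent of $\rho_p$, the even Weil representation $\pi_p$ of dimension $(p+1)/2$. It has an analogue $\pi_{p^2}$ for $\SL_2(\Z/p^2\Z)$, see Section \ref{sec:weil}. Throughout the paper $q$ denotes a number of the form $p$ or $p^2$ with $p\geq5$ prime. For a subgroup $\Lambda\leq\Gamma$ we denote the critical exponent by
\[
\delta(\Lambda):=\limsup_{R\to\infty}\frac{\log|\Lambda\cap B_R|}{2\log R}.
\]

\begin{theorem}\label{thm:thin}
Let $\Lambda\leq\Gamma$ satisfy $\delta(\Lambda)>1/2$. For every $C>0$ there is an element $a\in\C[\Lambda]$ such that
\[
\liminf_{q\to\infty}\|\pi_q(a)\|>C\,\|\lambda(a)\|.
\]
\end{theorem}

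\begin{remark}
The elements in Theorems \ref{thm:main} and \ref{thm:thin} are supported on the commutator subgroup of $\Gamma$, which is free. Thus the failure has nothing to do with torsion or with the centre.
\end{remark}

\subsubsection{Applications to permutation representations}
For a finite $\Gamma$-set $\Omega$, let $\rho_\Omega$ be the representation on the functions of mean zero on $\Omega$.

\begin{corollary}\label{cor:perm}
The lower bound \eqref{eq:lower} and Theorem \ref{thm:thin} hold for $\rho_\Omega$ as $p\to\infty$, when $\Omega$ is any of the following:
\begin{itemize}
\item the punctured plane $\F_p^2\setminus\{0\}$;
\item the projective line $\PP^1(\Z/p^2\Z)$;
\item the set of ordered pairs of distinct points of $\PP^1(\F_p)$, with $p\equiv1\pmod4$.
\end{itemize}
\end{corollary}

\subsection{Cubic graphs}
The sets in Theorem \ref{thm:main} are large, but the phenomenon is already visible in degree three. The involutions
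\[
s_0=\mat{0}{-1}{1}{0},\qquad s_1=\mat{-1}{-1}{2}{1},\qquad s_2=\mat{-1}{-2}{1}{1}
\]
generate a normal subgroup of index three in $\PSL_2(\Z)$, which is the free product of the three groups $\langle s_j\rangle$. The corresponding Cayley graphs $\mathcal G_p$ of $\PSL_2(\F_p)$ are therefore connected cubic graphs whose girth tends to infinity. The Ramanujan bound in degree three is $2\sqrt2=2.828\ldots$.

\begin{theorem}\label{thm:cubic}
For every sufficiently large prime $p\equiv1\pmod{24}$, the graph $\mathcal G_p$ has a non-trivial eigenvalue greater than $2.837$, of multiplicity at least $(p+1)/2$.

For every sufficiently large prime $p$, the Schreier graph of $s_0,s_1,s_2$ on $\PP^1(\Z/p^2\Z)$ has a non-trivial eigenvalue greater than $2.837$.
\end{theorem}

We stress that we do not settle the case of $\PP^1(\F_p)$ itself. That action gives the Steinberg representation, which is irreducible and different from $\pi_p$. What remains of Question \ref{q:main} is the following.

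\begin{question}
Let $\sigma_p$ be an irreducible representation of $\SL_2(\F_p)$ of dimension at least $p-1$. Is $\limsup_{p\to\infty}\|\sigma_p(a)\|\leq\|\lambda(a)\|$ for every $a\in\C[\Gamma]$?
\end{question}

\subsection{Idea of proof}
The Dedekind eta function is a theta series. If we sort the terms of $\eta(z/q)$ by residue class modulo $q$ and divide by $\eta(z)$, we obtain a vector $v_q(z)$ in the Weil representation. For $q\equiv1\pmod{24}$ it satisfies
\[
v_q(\gamma z)=\pi_q(\gamma)v_q(z),\qquad\gamma\in\Gamma.
\]
For fixed $z$ only about $\sqrt q$ terms of the series matter, and they lie in different residue classes. The inner product of $v_q(z)$ and $v_q(w)$ is then a Riemann sum for a Gaussian integral. In the limit we find a matrix coefficient of size $\|\gamma\|^{-1/2}$. This decay is too slow for the regular representation, and Theorems \ref{thm:main} and \ref{thm:thin} follow.

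For Theorem \ref{thm:cubic} we cannot choose the generators to suit the phases of the matrix coefficient, so we have to show that the phases do not cancel too much. We express the sum over non-backtracking paths through the powers of the operator
\[
L=e^{-\pi i/12}M+e^{\pi i/12}N
\]
on $L^2(\R)$, where $M$ is multiplication by $e^{-\pi t^2}$ and $N$ is convolution with the same function. The Ramanujan bound would force the spectral radius of $L$ to be at most $\sqrt2$. Although $L$ is not self-adjoint, it has a self-adjoint Schur complement, and a single Gaussian test function shows that $L$ has a real eigenvalue greater than $1.53$.

\begin{remark}
The ingredients are classical. The Weil representation is the quantized cat map of Hannay--Berry \cite{HB}, and $v_q(z)$ is a variant of the Gaussian wave packets that Faure--Nonnenmacher--De Bi\`evre \cite{FNDB} use to build scarred eigenstates of a single matrix. We apply such vectors to the whole group at once. The operators $M$ and $N$ belong to Howe's oscillator semigroup \cite{Howe}. The operator $L$ is a twisted transfer operator of the Farey map, in a Hilbert space model of the kind introduced by Mayer \cite{May} and Isola \cite{Iso}.
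\end{remark}

\subsection{Structure of the paper}
In Section \ref{sec:upper} we prove the upper bounds \eqref{eq:upper} and see why Selberg's conjecture stops short of strong convergence.\\
In Section \ref{sec:background} we collect facts about the modular group and the Weil representation.\\
In Section \ref{sec:theta} we construct the vectors $v_q(z)$ and compute their inner products.\\
In Section \ref{sec:failure} we complete the proofs of Theorems \ref{thm:main} and \ref{thm:thin}.\\
In Section \ref{sec:cubic} we study $L$ and find the exceptional eigenvalue.\\
In Section \ref{sec:perm} we deduce Corollary \ref{cor:perm} and Theorem \ref{thm:cubic}.

\section{Operator norms and the Laplace spectrum}\label{sec:upper}

The Laplace spectrum controls sums over $B_R$ of non-negative quantities. We use this standard principle of lattice point counting together with the large dimension of the representations of $\SL_2(\F_p)$, in the spirit of Sarnak--Xue \cite{SX}.

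Let $\sigma$ be a unitary representation of $\Gamma$ on a Hilbert space $V$. Consider the space of functions $f:\HH\to V$ with $f(\gamma z)=\sigma(\gamma)f(z)$ that are square integrable on $\Gamma\backslash\HH$. Let $D$ be the hyperbolic disc of radius $1$ about $i$, and for a unit vector $\xi\in V$ put
\[
f_\xi(z):=\sum_{\gamma\in\Gamma}\mathbf 1_{\gamma D}(z)\,\sigma(\gamma)\xi .
\]
Each point lies in $O(1)$ of the discs $\gamma D$, so $\|f_\xi\|\ll1$. Let $\mathcal A_R$ be the operator of integration over discs of radius $2\log R+2$. Unfolding gives
\[
\langle\mathcal A_Rf_\xi,f_{\xi'}\rangle=2\sum_{\gamma\in\Gamma}c(\gamma)\langle\sigma(\gamma)\xi,\xi'\rangle,
\]
where $c(\gamma)\geq0$ is the measure of the set of pairs in $\gamma D\times D$ at distance at most $2\log R+2$. Since $\|\gamma\|^2=2\cosh d(\gamma i,i)$, we have $c(\gamma)=\mathrm{area}(D)^2$ for $\gamma\in B_R$. Consequently, \emph{if all the numbers $\langle\sigma(\gamma)\xi,\xi'\rangle$ are non-negative}, then
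\begin{equation}\label{eq:positivity}
\sum_{\gamma\in B_R}\langle\sigma(\gamma)\xi,\xi'\rangle\ll\langle\mathcal A_Rf_\xi,f_{\xi'}\rangle .
\end{equation}
The operator $\mathcal A_R$ is a function of the Laplacian. It acts on constants by a scalar $O(R^2)$, and it has norm $O(R^{1+2\theta}\log R)$ on the part of the spectrum in $[1/4-\theta^2,\infty)$, by the usual estimate for the Selberg transform of a disc \cite[Chapters 1 and 12]{Iw}.

\begin{proof}[Proof of \eqref{eq:upper}]
First take $\sigma=\lambda$. The space of equivariant functions is then a copy of $L^2(\HH)$, where the spectrum is $[1/4,\infty)$. The norm of $\lambda(E)$ can be computed on non-negative vectors, and it increases with $E$. Hence \eqref{eq:positivity} gives $\|\lambda(E)\|\leq\|\lambda(B_R)\|\ll R\log R$.

Next let $\pi$ be a non-trivial irreducible representation of $\SL_2(\F_p)$, so that $\dim\pi\geq(p-1)/2$, and let $v,w$ be unit vectors. Take
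\[
\sigma=\pi\otimes\overline\pi,\qquad\xi=v\otimes\overline v,\qquad\xi'=w\otimes\overline w .
\]
The coordinates of $f_\xi$ and $f_{\xi'}$ lie in $L^2(\Gamma(p)\backslash\HH)$. The projection of $f_\xi$ to the constant functions is an absolute constant times the projection of $\xi$ to the $\sigma$-invariant vectors. By Schur's lemma the latter has norm $(\dim\pi)^{-1/2}$, and the same holds for $\xi'$. So \eqref{eq:positivity} gives
\[
\sum_{\gamma\in B_R}|\langle\pi(\gamma)v,w\rangle|^2\ll\frac{R^2}{p}+R^{1+2\theta}\log R .
\]
By Cauchy--Schwarz and $|E|\ll R^2$, we obtain $\|\rho_p(E)\|^2\ll R^4/p+R^{3+2\theta}\log R$.
\end{proof}

To obtain positivity we had to square the matrix coefficients. As a result, even Selberg's conjecture only shows in this way that they are at most $R^{-1/2+o(1)}$ in quadratic mean over $B_R$. The rest of the paper shows that this loss is real.

\section{Background}\label{sec:background}

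\subsection{The modular group}
We write $e(x):=e^{2\pi ix}$ and use principal square roots. Put
\[
S=\mat{0}{-1}{1}{0},\qquad T=\mat{1}{1}{0}{1},\qquad U=\mat{1}{0}{1}{1}=ST^{-1}S^{-1}.
\]
Each of the pairs $S,T$ and $T,U$ generates $\Gamma$. In particular, a character of $\Gamma$ is determined by its value at $T$. The commutator subgroup $\Gamma'$ has index $12$ and is free of rank two, and we fix a basis of it. Haagerup's inequality \cite[Lemma 1.4]{Haa} states that $\|\lambda(a)\|\leq(k+1)\|a\|_2$ if $a\in\C[\Gamma']$ is supported on the reduced words of length $k$. Hence
\begin{equation}\label{eq:haagerup}
\|\lambda(a)\|\leq(m+1)^{3/2}\|a\|_2
\end{equation}
if $a$ is supported on the words of length at most $m$.

The Dedekind eta function has no zeros in $\HH$, and it satisfies $\overline{\eta(-\overline z)}=\eta(z)$ and
\begin{equation}\label{eq:eta}
\begin{gathered}
\eta(Tz)=e(\tfrac1{24})\eta(z),\qquad\eta(Sz)=(z/i)^{1/2}\eta(z),\\
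\eta(Uz)=e(-\tfrac1{24})(z+1)^{1/2}\eta(z).
\end{gathered}
\end{equation}

\subsection{The Weil representation}\label{sec:weil}
Let $\psi(x):=e(\overline{24}x/q)$, where $\overline{24}$ is the inverse of $24$ modulo $q$. We recall the following facts, see \cite{Nobs}, \cite{CMS}. There is a unitary representation $\omega_q$ of $\SL_2(\Z/q\Z)$ on $\ell^2(\Z/q\Z)$ such that
\begin{equation}\label{eq:weil}
\begin{gathered}
\omega_q(T)f(x)=\psi(x^2)f(x),\qquad\omega_q(S)f(x)=\frac{\varepsilon_q}{\sqrt q}\sum_{y\bmod q}\psi(-2xy)f(y),\\
\omega_q\mat{u}{0}{0}{u^{-1}}f(x)=\Big(\frac uq\Big)f(ux),
\end{gathered}
\end{equation}
where $|\varepsilon_q|=1$ and $(\frac uq)$ is the Jacobi symbol. If $q=p$, the even functions form an irreducible subspace $V_p$ of dimension $(p+1)/2$. If $q=p^2$, the unit vector
\[
f_0:=p^{-1/2}\mathbf 1_{p\Z/p^2\Z}
\]
is invariant, and its orthogonal complement in the even functions is an irreducible subspace $V_{p^2}$ of dimension $(p^2-1)/2$.

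We denote by $\pi_q$ the representation of $\Gamma$ on $V_q$. By \eqref{eq:weil} it factors through $\PSL_2(\Z)$ when $q\equiv1\pmod4$. Since $\pi_p$ is a constituent of $\rho_p$, we have $\|\rho_p(a)\|\geq\|\pi_p(a)\|$ for all $a\in\C[\Gamma]$.

\section{Theta functions with values in the Weil representation}\label{sec:theta}

For $z,w\in\HH$ define
\[
K(z,w):=\frac{1}{\eta(z)\overline{\eta(w)}}\Big(\frac{z-\overline w}{i}\Big)^{-1/2}.
\]

\begin{proposition}\label{prop:theta}
There are maps $v_q:\HH\to V_q$ and characters $\nu_q$ of $\Gamma$, with $\nu_q(T)=e(\frac{q-1}{24})$, such that
\begin{equation}\label{eq:equivariance}
v_q(\gamma z)=\nu_q(\gamma)\pi_q(\gamma)v_q(z)\qquad\text{for all }\gamma\in\Gamma,\ z\in\HH,
\end{equation}
and
\begin{equation}\label{eq:kernel}
\lim_{q\to\infty}\langle v_q(z),v_q(w)\rangle=K(z,w)\qquad\text{for all }z,w\in\HH.
\end{equation}
\end{proposition}

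Note that $\nu_q$ is always trivial on $\Gamma'$, and that it is trivial on $\Gamma$ if $q\equiv1\pmod{24}$.

\begin{proof}
Let $\chi$ be the primitive Dirichlet character modulo $12$. It is real and even, and its Gauss sum is $\sqrt{12}$. Define an even function $\Theta_q(z)\in\ell^2(\Z/q\Z)$ by
\[
\Theta_q(z)(x):=\sum_{n\equiv x\,(q)}\chi(n)\,e\Big(\frac{n^2z}{24q}\Big).
\]
If $\chi(n)\neq0$, then $n^2\equiv q^2\equiv1\pmod{24}$, so the Chinese remainder theorem gives $e(n^2/24q)=e(q/24)\psi(n^2)$. Therefore
\begin{equation}\label{eq:thetaT}
\Theta_q(Tz)=e(q/24)\,\omega_q(T)\Theta_q(z).
\end{equation}
For a function $b$ on $\Z$ of period $12q$, Poisson summation gives
\[
\sum_{n\in\Z}b(n)e\Big(\frac{-n^2}{24qz}\Big)=(z/i)^{1/2}\sum_{m\in\Z}\widehat b(m)e\Big(\frac{m^2z}{24q}\Big),
\]
where $\widehat b(m):=(12q)^{-1/2}\sum_{r\bmod12q}b(r)e(rm/12q)$. For $b(n)=\chi(n)\mathbf 1_{n\equiv x\,(q)}$, this finite sum splits into a Gauss sum modulo $12$ and a single term modulo $q$, and we find
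\[
\widehat b(m)=\chi(q)\chi(m)\,q^{-1/2}\psi(2xm).
\]
Since $\Theta_q(z)$ is even, this shows that
\begin{equation}\label{eq:thetaS}
\Theta_q(Sz)=\chi(q)\overline{\varepsilon_q}\,(z/i)^{1/2}\,\omega_q(S)\Theta_q(z).
\end{equation}

Now put
\[
G_q(z):=\Big(\frac3{4q}\Big)^{1/4}\frac{\Theta_q(z)}{\eta(z)} .
\]
By \eqref{eq:eta}, \eqref{eq:thetaT} and \eqref{eq:thetaS}, for $\gamma\in\{S,T\}$ there is a constant $\nu_q(\gamma)$ of modulus one with $G_q(\gamma z)=\nu_q(\gamma)\omega_q(\gamma)G_q(z)$, and $\nu_q(T)$ has the stated value. The same then holds for every $\gamma\in\Gamma$. As $G_q$ is not identically zero, the constants are unique and form a character. We let $v_q(z)$ be the orthogonal projection of $G_q(z)$ to $V_q$, and \eqref{eq:equivariance} follows.

For fixed $z,w$ we have
\[
\langle\Theta_q(z),\Theta_q(w)\rangle=\sum_{n\equiv m\,(q)}\chi(n)\chi(m)\,e\Big(\frac{n^2z-m^2\overline w}{24q}\Big).
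\]
The terms with $n\neq m$ satisfy $\max(|n|,|m|)\geq q/2$, so their total is exponentially small in $q$. Put $\tau=(z-\overline w)/i$, which has positive real part. The terms with $n=m$ form a Riemann sum over the integers prime to $6$, and
\[
\sum_{(n,6)=1}e^{-\pi\tau n^2/12q}\sim\frac{\sqrt{12q}}3\int_\R e^{-\pi\tau t^2}dt=\Big(\frac{4q}3\Big)^{1/2}\tau^{-1/2}.
\]
Thus $\langle G_q(z),G_q(w)\rangle\to K(z,w)$. If $q=p$, then $v_q=G_q$. If $q=p^2$, the projection only removes the component along $f_0$, which is negligible because
\[
\langle\Theta_{p^2}(z),f_0\rangle=p^{-1/2}\chi(p)\sum_{n\in\Z}\chi(n)e(n^2z/24)=O_z(p^{-1/2}).
\]
This proves \eqref{eq:kernel}.
\end{proof}

Put $\varphi(\gamma):=K(\gamma i,i)/K(i,i)$.

\begin{corollary}\label{cor:coefficient}
For every $\gamma\in\Gamma$ we have
\begin{equation}\label{eq:size}
|\varphi(\gamma)|=\Big(\frac4{\|\gamma\|^2+2}\Big)^{1/4}\geq\|\gamma\|^{-1/2}.
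\end{equation}
For every $a=\sum_\gamma a(\gamma)\gamma\in\C[\Gamma']$ we have
\begin{equation}\label{eq:test}
\liminf_{q\to\infty}\|\pi_q(a)\|\geq\Big|\sum_\gamma a(\gamma)\varphi(\gamma)\Big|.
\end{equation}
\end{corollary}

\begin{proof}
Write $\gamma=(\gamma_{jk})$ and $j=\gamma_{21}i+\gamma_{22}$. Then $|\eta(\gamma i)|=|j|^{1/2}|\eta(i)|$ and
\[
|j|^2\,|\gamma i+i|^2=(\gamma_{11}+\gamma_{22})^2+(\gamma_{12}-\gamma_{21})^2=\|\gamma\|^2+2.
\]
This gives the equality in \eqref{eq:size}, and the inequality holds since $\|\gamma\|^2\geq2$. By Proposition \ref{prop:theta}, the quotient $\langle\pi_q(a)v_q(i),v_q(i)\rangle/\|v_q(i)\|^2$ tends to $\sum_\gamma a(\gamma)\varphi(\gamma)$, which proves \eqref{eq:test}.
\end{proof}

\section{Failure of strong convergence}\label{sec:failure}

\subsection{The full modular group}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to prove \eqref{eq:lower}. Since $\Gamma'$ has finite index, $|\Gamma'\cap B_R|\gg R^2$. One of the four closed quadrants of $\C$ contains $\varphi(\gamma)$ for at least a quarter of the elements $\gamma\in\Gamma'\cap B_R$. Let $E$ be the set of these elements. By Corollary \ref{cor:coefficient},
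\begin{equation}\label{eq:lowerq}
\liminf_{q\to\infty}\|\pi_q(E)\|\geq\frac1{\sqrt2}\sum_{\gamma\in E}|\varphi(\gamma)|\geq\frac{|E|}{\sqrt{2R}}\gg R^{3/2}.
\end{equation}
This implies \eqref{eq:lower}. For large $R$, comparison with the first bound in \eqref{eq:upper} shows that \eqref{eq:strong} fails for $a=E$ along every subsequence.
\end{proof}

\subsection{Thin subgroups}
We first pass to a large free subsemigroup. This is a familiar ping-pong construction, compare Bishop--Jones \cite{BJ}.

\begin{lemma}\label{lem:pingpong}
Let $\Lambda\leq\Gamma$ satisfy $\delta(\Lambda)>1/2$. There is a finite set $E\subset\Lambda$ with $\sum_{\gamma\in E}\|\gamma\|^{-1}>1$ such that, for every $n\geq1$, the $|E|^n$ products of $n$ elements of $E$ are distinct.
\end{lemma}

\begin{proof}
We use the angular metric on $\PP^1(\R)$, and implied constants may depend on $\Lambda$. A subgroup of $\Gamma$ that fixes a point of $\PP^1(\R)$ is cyclic modulo $\pm I$, and so has critical exponent at most $1/2$. Hence $\Lambda$ has no fixed point. By compactness, there are a finite set $F\subset\Lambda$ and $\varepsilon>0$ such that for all $x,y\in\PP^1(\R)$ some $h\in F$ satisfies $\dist(hx,y)\geq4\varepsilon$. Partition $\PP^1(\R)$ into finitely many arcs, so short that the arcs and their translates by $F$ have diameter at most $\varepsilon$.

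There are $\beta>0$ and arbitrarily large $R$ such that at least $R^{1+\beta}$ elements $\gamma\in\Lambda$ satisfy $R\leq\|\gamma\|\leq2R$. For such $\gamma$, let $x_\gamma$ be the line spanned by a longest column of $\gamma$, and let $y_\gamma$ be the line that $\gamma$ contracts most. By the pigeonhole principle we may keep $\gg R^{1+\beta}$ of these elements, with all $x_\gamma$ in one arc $I_1$ and all $y_\gamma$ in one arc $I_2$. Choose $h\in F$ with $\dist(hI_1,I_2)\geq2\varepsilon$, and put
\[
I_0:=\{x\in\PP^1(\R):\dist(x,I_2)\geq\varepsilon\}\supset hI_1.
\]
If a unit vector $u$ spans a line in $I_0$, then $|\gamma u|\gg R$. The longest column of $\gamma$ also has length $\gg R$, and its determinant with $\gamma u$ is at most $1$ in absolute value. Hence $\gamma I_0$ lies within $O(R^{-2})$ of $x_\gamma$. In particular $h\gamma I_0\subset I_0$ when $R$ is large.

The lines $x_\gamma$ are spanned by primitive integer vectors of length at most $2R$, so distinct ones are $\gg R^{-2}$ apart. Each line arises from $O(1)$ matrices, since the shorter column is determined by the longer one up to sign and to adding multiples of it. We may therefore keep a further positive proportion of the $\gamma$ so that the sets $\gamma I_0$ are pairwise disjoint. Let $E$ consist of the corresponding elements $h\gamma$. They map $I_0$ to pairwise disjoint subsets of $I_0$, so different words of the same length have different products. Finally $\sum_{\gamma\in E}\|\gamma\|^{-1}\gg R^\beta$, which exceeds $1$ for large $R$.
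\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
The group $\Lambda\cap\Gamma'$ has finite index in $\Lambda$, and so it has the same critical exponent. Let $E\subset\Lambda\cap\Gamma'$ be given by Lemma \ref{lem:pingpong}, and put
\[
a_n:=\sum_{\gamma\in E^n}\overline{\varphi(\gamma)}\,\gamma .
\]
By \eqref{eq:size} and the submultiplicativity of the Frobenius norm,
\[
\|a_n\|_2^2\geq\sum_{\gamma\in E^n}\|\gamma\|^{-1}\geq\Big(\sum_{\gamma\in E}\|\gamma\|^{-1}\Big)^n,
\]
so $\|a_n\|_2$ grows exponentially with $n$. From \eqref{eq:test} and \eqref{eq:haagerup} we get
\[
\liminf_{q\to\infty}\|\pi_q(a_n)\|\geq\|a_n\|_2^2,\qquad\|\lambda(a_n)\|\ll_En^{3/2}\|a_n\|_2.
\]
It suffices to take $a=a_n$ with $n$ large.
\end{proof}

\section{An exceptional eigenvalue in degree three}\label{sec:cubic}

The aim of this section is the following result.

\begin{proposition}\label{prop:eigenvalue}
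For all sufficiently large $q\equiv1\pmod{24}$, the self-adjoint operator $\pi_q(s_0+s_1+s_2)$ has an eigenvalue greater than $1.53+2/1.53=2.8371\ldots$.
\end{proposition}

\subsection{From adjacency operators to non-backtracking operators}
Words in $T$ and $U$ describe non-backtracking paths in the cubic tree. The next lemma is a form of the Ihara--Bass relation between such paths and the adjacency spectrum. For $\sqrt2<r<2$ put
\begin{align*}
\mathcal D_r&:=\{x\in\C:|x|>\sqrt2,\ x+2/x\notin[-3,\,r+2/r]\}\\
&\phantom{:}=\{x\in\C:|x|>\sqrt2\}\setminus[-2,r].
\end{align*}
This is a connected open set containing $\{|x|>2\}$.

\begin{lemma}\label{lem:resolvent}
Let $\pi$ be a finite dimensional unitary representation of $\PSL_2(\Z)$, and suppose that all eigenvalues of $A:=\pi(s_0+s_1+s_2)$ are at most $r+2/r$. Put $W:=\pi(T+U)$. Then $x-W$ is invertible for $x\in\mathcal D_r$, and $\|(x-W)^{-1}\|$ is bounded on compact subsets of $\mathcal D_r$ independently of $\pi$.
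\end{lemma}

\begin{proof}
The element $Q=\mat{0}{1}{-1}{-1}$ has order three, and in $\PSL_2(\Z)$ we have
\[
T=SQ,\qquad U=SQ^{-1},\qquad s_j=Q^jSQ^{-j}.
\]
We omit $\pi$ from the notation. Let $P=(1+Q+Q^{-1})/3$ be the orthogonal projection to the $Q$-invariant vectors. Then $W=S(3P-1)$ and $W^{-1}=(\frac32P-1)S$, so that $\|W^{-1}\|\leq1$ and
\begin{equation}\label{eq:H}
H:=W+2W^{-1}=3(SP+PS-S)=\tfrac32\big(S(2P-1)+(2P-1)S\big).
\end{equation}
Both $S$ and $2P-1$ are self-adjoint involutions. The last expression therefore shows that $H$ is self-adjoint, has norm at most $3$, and commutes with $S$ and $P$. It suffices to treat the eigenspace of one eigenvalue $h$ of $H$.

If $P$ vanishes on this eigenspace, then $W=-S$ there, and the resolvent has norm at most $(|x|-1)^{-1}$. Otherwise the eigenspace contains a non-zero vector $v=Pv$, and $hv=3PSv=Av$. Hence $h\in[-3,r+2/r]$. On the eigenspace we have
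\[
(x-W)(x-2W^{-1})=x\,(x+2/x-h),
\]
so the resolvent has norm at most $(1+2/|x|)\,|x+2/x-h|^{-1}$.
\end{proof}

\subsection{The transfer operator}
Let $\mathcal H$ be the space of even functions in $L^2(\R)$. The Fourier transform $J$, with kernel $e(-tt')$, is a self-adjoint involution of $\mathcal H$. Let $M$ be multiplication by $e^{-\pi t^2}$, and put
\[
N:=JMJ,\qquad L:=e(-\tfrac1{24})M+e(\tfrac1{24})N.
\]
The Gaussians $k_z(t):=e^{-\pi zt^2}$, with $\re z>0$, satisfy
\begin{equation}\label{eq:gauss}
\begin{gathered}
\int_\R k_z(t)k_w(t)\,dt=(z+w)^{-1/2},\qquad Jk_z=z^{-1/2}k_{1/z},\\
Mk_z=k_{z+1},\qquad Nk_z=(z+1)^{-1/2}k_{z/(z+1)}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:L}
The resolvent $(x-L)^{-1}$ is meromorphic in $|x|>1$, and it has a pole at a real point $x_0$ with $1.53<x_0<2$.
\end{lemma}

\begin{proof}
The operator $MN$ is given by the square integrable kernel $e^{-\pi t^2}e^{-\pi(t-t')^2}$, so $MN$ and $NM$ are compact. Hence $L^n$ differs from $e(-\frac n{24})M^n+e(\frac n{24})N^n$ by a compact operator, and the essential spectral radius of $L$ is at most $1$. By the analytic Fredholm theorem the resolvent is meromorphic in $|x|>1$. It remains to find a point of the spectrum in $(1.53,2)$.

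Write
\[
L=cX+isY,\qquad X=M+N,\quad Y=N-M,\quad c=\cos\tfrac\pi{12},\quad s=\sin\tfrac\pi{12}.
\]
Let $\mathcal H_\pm$ be the $\pm1$-eigenspaces of $J$. The positive operator $X$ preserves them, and we call its restrictions $X_\pm$. The self-adjoint operator $Y$ interchanges them.

We begin by bounding $X_-$. For $f\in\mathcal H_-$ we have $\langle Xf,f\rangle=2\langle Mf,f\rangle$. As $(1-J)/2$ is the projection to $\mathcal H_-$, it follows that
\[
\|X_-\|=2\,\big\|M^{1/2}\tfrac{1-J}2\big\|^2=\|M^{1/2}(1-J)M^{1/2}\|=\|M-C\|,
\]
where $C:=M^{1/2}JM^{1/2}$. The self-adjoint operator $C$ has kernel $e^{-\pi(t^2+t'^2)/2}\cos(2\pi tt')$. The sum of the squares of its eigenvalues is therefore
\[
\iint_{\R^2}e^{-\pi(t^2+t'^2)}\cos^2(2\pi tt')\,dt\,dt'=\tfrac12\big(1+\tfrac1{\sqrt5}\big).
\]
With $g=(1+\sqrt5)/2$, formula \eqref{eq:gauss} gives $Ck_{g-1/2}=g^{-1/2}k_{g-1/2}$. So every negative eigenvalue of $C$ has square at most
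\[
\tfrac12\big(1+\tfrac1{\sqrt5}\big)-g^{-1}=1-\tfrac2{\sqrt5}<0.325^2.
\]
Since $M-C\geq0$ and $M\leq1$, we get $\|X_-\|\leq1.325$, and thus $c\|X_-\|<1.28$.

For real $x>1.28$ the operator $x-cX_-$ is positive and invertible. Taking the Schur complement with respect to $\mathcal H_+\oplus\mathcal H_-$, we see that $x-L$ is invertible if and only if $x-Z(x)$ is, where
\[
Z(x):=cX_+-s^2\,Y(x-cX_-)^{-1}Y
\]
is a self-adjoint operator on $\mathcal H_+$. Let $m(x)$ be the maximum of the spectrum of $Z(x)$. It is continuous in $x$, and $m(2)\leq2c<2$.

For a lower bound we use the unit vector $f=2^{1/4}k_1\in\mathcal H_+$. From \eqref{eq:gauss},
\[
\langle Mf,f\rangle=\sqrt{2/3},\qquad\|Mf\|^2=\|Nf\|^2=1/\sqrt2,\qquad\langle Mf,Nf\rangle=\sqrt{2/5}.
\]
Hence
\[
c\langle Xf,f\rangle=1+\tfrac1{\sqrt3}>1.577,\qquad\|Yf\|^2=\sqrt2-2\sqrt{2/5}<0.15,
\]
and $s^2=(2-\sqrt3)/4<0.067$. These give
\[
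m(1.53)\geq\langle Z(1.53)f,f\rangle>1.577-\frac{0.067\cdot0.15}{1.53-1.28}>1.536.
\]
By the intermediate value theorem, $m(x_0)=x_0$ for some $x_0\in(1.53,2)$. Then $x_0-Z(x_0)$ is not invertible, and neither is $x_0-L$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:eigenvalue}}
The quadrant $\mathcal Q:=\{z\in\C:\re z>0,\ \im z>0\}$ is preserved by $T$ and $U$. For $z\in\mathcal Q$ both $v_q(z)$ and
\[
\kappa_z:=k_z/\eta(z)\in\mathcal H
\]
are defined. By \eqref{eq:eta} and \eqref{eq:gauss}, for $z,w\in\mathcal Q$ we have
\[
\kappa_{Tz}=e(-\tfrac1{24})M\kappa_z,\qquad\kappa_{Uz}=e(\tfrac1{24})N\kappa_z,\qquad K(z,-\overline w)=e(\tfrac18)\int_\R\kappa_z\kappa_w\,dt.
\]
Let $q\equiv1\pmod{24}$ and $W_q:=\pi_q(T+U)$. Since $\nu_q$ is trivial, $W_q^nv_q(z)$ is the sum of $v_q(\gamma z)$ over the $2^n$ words $\gamma$ of length $n$ in $T$ and $U$. The corresponding sum of the $\kappa_{\gamma z}$ is $L^n\kappa_z$. So \eqref{eq:kernel} gives, for each $n\geq0$,
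\begin{equation}\label{eq:moments}
\lim_{q\to\infty}\langle W_q^nv_q(z),v_q(-\overline w)\rangle=e(\tfrac18)\int_\R(L^n\kappa_z)\,\kappa_w\,dt .
\end{equation}

Put $r=1.53$, and suppose that the proposition fails for an infinite sequence of $q$. Fix $z,w\in\mathcal Q$. By Lemma \ref{lem:resolvent} and \eqref{eq:kernel}, along this sequence the functions
\[
\Phi_q(x):=\langle(x-W_q)^{-1}v_q(z),v_q(-\overline w)\rangle
\]
are holomorphic and locally uniformly bounded on $\mathcal D_r$. We have $\|W_q\|\leq2$ and $\|L\|\leq2$. For $|x|>2$ we may therefore expand the resolvents and apply \eqref{eq:moments} term by term, which gives
\[
\Phi_q(x)\longrightarrow\Phi(x):=e(\tfrac18)\int_\R\big((x-L)^{-1}\kappa_z\big)\,\kappa_w\,dt .
\]
By Vitali's theorem, $\Phi_q$ converges to a holomorphic function on all of $\mathcal D_r$. Thus the meromorphic function $\Phi$ has no pole in $\mathcal D_r$.

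The point $x_0$ of Lemma \ref{lem:L} lies in $\mathcal D_r$. Let $\Pi\neq0$ be the leading Laurent coefficient of $(x-L)^{-1}$ at this pole. We have just shown that
\[
\int_\R(\Pi k_z)\,k_w\,dt=0\qquad\text{for all }z,w\in\mathcal Q.
\]
The functions $k_z$ with $z\in\mathcal Q$ span a dense subspace of $\mathcal H$, by analytic continuation and the injectivity of the Laplace transform. Hence $\Pi=0$, which is a contradiction.\qed

\section{Permutation representations}\label{sec:perm}

By Frobenius reciprocity, the non-trivial irreducible representation $\pi_q$ occurs in $\rho_\Omega$, for a transitive $\SL_2(\Z/q\Z)$-set $\Omega$, as soon as $V_q$ contains a non-zero vector fixed by the stabilizer of a point.

\begin{proof}[Proof of Corollary \ref{cor:perm}]
In view of \eqref{eq:lowerq} and Theorem \ref{thm:thin}, it suffices to find such a vector in each case. We read them off from \eqref{eq:weil}.

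For $\F_p^2\setminus\{0\}$ the stabilizer is generated by $T$, which fixes $\mathbf 1_{\{0\}}\in V_p$.

For $\PP^1(\Z/p^2\Z)$ the stabilizer is the upper triangular group. The Jacobi symbol modulo $p^2$ is trivial on units, so this group fixes the non-zero vector $\mathbf 1_{\{0\}}-p^{-1/2}f_0\in V_{p^2}$.

For pairs of distinct points of $\PP^1(\F_p)$ the stabilizer is the diagonal group. It fixes the function $x\mapsto(\frac xp)$, which is even when $p\equiv1\pmod4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
If $p\equiv1\pmod{24}$, then $\pi_p$ is a non-trivial irreducible representation of $\PSL_2(\F_p)$, and so it occurs $(p+1)/2$ times in the functions of mean zero on that group. Proposition \ref{prop:eigenvalue} with $q=p$ gives the first statement. For every prime $p\geq5$ we have $p^2\equiv1\pmod{24}$, and we have just seen that $\pi_{p^2}$ occurs in the functions of mean zero on $\PP^1(\Z/p^2\Z)$. Proposition \ref{prop:eigenvalue} with $q=p^2$ gives the second statement.
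\end{proof}

\end{document}
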